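\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\zl}{\lambda}
\newcommand{\zs}{\sigma}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\adj}{adj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Inverse Scattering and Sharp Global Well-posedness of the Continuous Classical Heisenberg Ferromagnet Equation in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

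\begin{document}
\maketitle

\begin{abstract}
The Heisenberg ferromagnet equation on the line is studied for measurable data that differ from a constant by a square-integrable function on each half-line. The Inverse Scattering Transform is constructed with no differentiability and with no hypothesis on eigenvalues or spectral singularities. A single geometric condition is needed: the curve whose tangent is the magnetization must not retrace itself. Under this condition the scattering map is a homeomorphism onto an explicit set, and the classical flow extends to a continuous global flow in $L^2$, half a derivative below scaling. The condition is also necessary: at every datum violating it, and for every nonzero time, the classical flow has no continuous extension. Continuous, $H^{1/2}$ and polygonal data are covered, as are infinite superpositions of solitons.
\end{abstract}

\section{Introduction}\label{sec:1}

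Droplets and domain walls in ferromagnets \cite{KIK} may be much narrower than the sample, and are then naturally idealized by profiles with jumps. The same idealization is used for vortex filaments with corners \cite{GRV}. It is meaningful only if the evolution does not depend on how the singularities are smoothed. In this paper we decide exactly when this is so, for the simplest model common to the two settings.

Let $m(x,t)$ take values in the unit sphere $\mathbb S^2\subset\R^3$, and fix $e_\pm\in\mathbb S^2$. We consider the Heisenberg ferromagnet equation
\begin{equation}\label{HF}
m_t=m\wedge m_{xx},\qquad m(x,t)\to e_\pm\quad\text{as }x\to\pm\infty .
\end{equation}
The usual choice is $e_+=e_-=e_3$. The equation governs the tangent $m=\gamma_x$ of a curve moving by the binormal flow $\gamma_t=\gamma_x\wedge\gamma_{xx}$. Its scale-invariant Sobolev space is $\dot H^{1/2}$. With $\zs=(\zs_1,\zs_2,\zs_3)$ the Pauli matrices, \eqref{HF} is the compatibility condition of Takhtajan's Lax pair \cite{T}
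\begin{equation}\label{Lax}
V_x=i\zl\,(m\cdot\zs)V,\qquad V_t=BV,\qquad B=2i\zl^2\,m\cdot\zs+i\zl\,(m\wedge m_x)\cdot\zs .
\end{equation}
(The sign of $B$ required by \eqref{HF} is opposite to the one printed in \cite{DLSMV}.)

The Inverse Scattering Transform (IST) for rapidly decreasing data goes back to \cite{T,ZT,FT}. Demontis, Lombardo, Sommacal, van der Mee and Vargiu \cite{DLSMV} developed it when $m-e_3$ and $m'$ are integrable, $m_3>-1$, and there are no spectral singularities; see also \cite{BGL}. They also gave a closed formula for the multi-soliton solutions. For the gauge equivalent nonlinear Schr\"odinger (NLS) equation, spectral singularities were handled by Zhou \cite{Zhou} and by Bilman and Miller \cite{BM}. The NLS potential is at the level of $m'$, so that route also needs a derivative of $m$.

The Cauchy problem has mostly been studied through the same equivalence \cite{CSU,NSVZ}. The sharp Sobolev result for NLS, by Harrop-Griffiths, Killip and Vi\c san \cite{HKV}, is well-posedness in $H^s$ for $s>-1/2$. This corresponds to $m$ strictly more regular than $H^{1/2}$. At critical regularity, solutions are known for structured families of data with corners \cite{GRV,BV1,BV2,BLTV}. For arbitrary closed rectifiable curves, Jerrard and Smets \cite{JS1} constructed generalized binormal flows by compactness. They proved uniqueness when a smooth embedded solution exists, and asked whether limits of smooth flows can lose length or develop oscillations. On the circle they showed that the flow is discontinuous for the weak $H^{1/2}$ topology \cite{JS2}. We know of no earlier well-posedness theorem for \eqref{HF} covering all $H^{1/2}$ data, or all data of \cite{DLSMV}.

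This paper has two goals. The first is to construct the IST, and to solve \eqref{HF} globally with it, under the following two conditions.

\begin{assumption}\label{HP1}
The map $m:\R\to\mathbb S^2$ is measurable, and the quantities
\[
M^+(x)=\int_x^\infty(1-m\cdot e_+),\qquad M^-(x)=\int_{-\infty}^x(1-m\cdot e_-)
\]
are finite. Equivalently, $m-e_\pm\in L^2(\R_\pm)$.
\end{assumption}

\begin{assumption}\label{HP2}
No arc of the curve $\gamma(x)=\int_0^xm$ is tree-like.
\end{assumption}

Following Hambly and Lyons \cite{HL}, the arc $\gamma|_{[a,b]}$, $a<b$, is \emph{tree-like} if there is a Lipschitz function $H\ge0$ on $[a,b]$ with $H(a)=H(b)=0$ and
\begin{equation}\label{height}
|\gamma(y)-\gamma(x)|\le H(x)+H(y)-2\min_{[x,y]}H,\qquad a\le x\le y\le b .
\end{equation}
Such an arc is a loop that cancels itself by exact backtracking. Every locally injective curve satisfies Assumption \ref{HP2}, and hence so does every continuous $m$.

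We write $\X$ for the set of profiles satisfying Assumption \ref{HP1}, with the distance $\|m-\tilde m\|_{L^2}$, and $\G\subset\X$ for those satisfying both assumptions. We write $\cS$ for the dense set of $m\in\X$ whose derivative is a Schwartz function. We use the classical fact that each $m_0\in\cS$ launches a global smooth solution with $m_x\in C^\infty(\R_t;\text{Schwartz})$ and limits $e_\pm$. It follows from the gauge equivalence \cite{ZT,FT} and the corresponding result for NLS \cite{HNT}. These solutions will be called \emph{classical}.

Theorem \ref{thm:IST} states that the scattering map is a homeomorphism of $\G$ onto an explicit set. Theorem \ref{thm:main} states that the classical flow extends to a continuous group on $\G$, computed by a factorization of the scattering data. In particular, all smoothings of a datum in $\G$ lead to the same limit, strongly in $L^2$. This removes from \cite{DLSMV} the hypotheses on $m'$, on $m_3$ and on the spectrum, and relaxes $L^1$ decay to $L^2$ decay.

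The second goal is to show that Assumption \ref{HP2} cannot be weakened. Theorems \ref{thm:main} and \ref{thm:sharp} together give, for every $m_0\in\X$ and every $t\ne0$:
\begin{quote}
\emph{The classical solutions at time $t$ converge in $\X$, for every sequence of data in $\cS$ tending to $m_0$, if and only if $m_0$ satisfies Assumption \ref{HP2}.}
\end{quote}

Several ingredients have antecedents. The Plancherel argument, the absence of common inner factors and the layer stripping are modelled on the discrete nonlinear Fourier transform \cite{TT,Tsai,AMT}. Entire solutions of the Lax pair normalized at a point are used in \cite{BM}. Flows are defined by factorization in \cite{SW,Kot}, and Hardy space methods give critical well-posedness for half-wave maps in \cite{GL}. Recovering length from hyperbolic development is due to \cite{HL} and was pursued in \cite{BG}. The related length conjecture for signatures was recently proved by Medwed \cite{Med}, by a different method that uses no fixed development. Our use of real trees follows \cite{MS,BGLY}.

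Section \ref{sec:2} contains the scattering theory and the construction of the flow. Section \ref{sec:3} proves the necessity of Assumption \ref{HP2}. Section \ref{sec:4} treats particular classes of solutions, and Section \ref{sec:5} lists what remains open. A lemma from function theory is proved in Appendix \ref{sec:A}.

\section{Direct and inverse scattering theory}\label{sec:2}

Time is omitted until Subsection \ref{sub:time}. Matrices carry the operator norm, $\dagger$ is the conjugate transpose, and $\adj$ is the adjugate. Analytic functions on the upper half-plane $\C^+$ are identified with their nontangential boundary values.

\subsection{Functions in the half-plane}

Let $G$ be a scalar, vector or matrix analytic function on $\C^+$ such that $e^{-ia\zl}G$ is bounded for some real $a$. We denote by $h(G)$ the supremum of such $a$, with $h(0)=+\infty$. It is the minimum of the values of $h$ on the entries. Also $h(G_1+G_2)\ge\min\{h(G_1),h(G_2)\}$, with equality when the two values differ. By the maximum principle,
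\begin{equation}\label{PL}
\|G\|\le1\ \text{ a.e. on }\R\quad\Longrightarrow\quad\|G(\zl)\|\le e^{-h(G)\im\zl}\ \text{ on }\C^+ .
\end{equation}
For scalar $g$ put
\[
N(R,g)=\frac{2}{\pi R}\int_0^\pi\log\frac1{|g(Re^{i\vartheta})|}\,\sin\vartheta\,d\vartheta .
\]
The next lemma is classical (cf.\ \cite[Chapter 1]{dB}); a proof is given in Appendix \ref{sec:A}.

\begin{lemma}\label{L1}
Let $g\not\equiv0$ be analytic on $\C^+$ with $|g|\le1$.
\begin{itemize}
\item[(a)] If $r=|\zl|/R<1$, then $\frac{1-r^2}{(1+r)^4}\,N(R,g)\im\zl\le\log\frac1{|g(\zl)|}$. Moreover $N(R,g)\ge h(g)$, and $N(R,g)\to h(g)$ as $R\to\infty$.
\item[(b)] If $h(G)$ is defined and finite, then $K^{-1}\log\|G(Kz)\|\to-h(G)\im z$ in $L^1_{\rm loc}(\C^+)$ as $K\to\infty$.
\item[(c)] Let $G$ be analytic on $\C^+$, bounded on bounded sets, with $\|G\|\le1$ a.e.\ on $\R$. If $\|gG\|\le C$ for $|\zl|=R$, where $C\ge1$, then
\[
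\log\|G(\zl)\|\le12\im\zl\,\big(N(R,g)+2R^{-1}\log C\big),\qquad|\zl|\le R/2 .
\]
In particular, if $gG$ is bounded and $h(g)=0$, then $\|G\|\le1$.
\end{itemize}
\end{lemma}

By (b), $h(gG)=h(g)+h(G)$. Also by (b), an inequality $\|G_1\|\|G_2\|\le\|G_3\|\|G_4\|+\|G_5\|\|G_6\|$ on $\C^+$ implies
\begin{equation}\label{trop}
h(G_1)+h(G_2)\ge\min\{h(G_3)+h(G_4),\,h(G_5)+h(G_6)\}.
\end{equation}

Let $\cU$ be the group of entire matrix functions $E$ with $E(0)=I$ and $E(\zl)\in SU(2)$ for real $\zl$. They satisfy $\|E(\bar\zl)\|=\|E(\zl)^{-1}\|=\|E(\zl)\|\ge1$.

\begin{lemma}\label{L2}
Let $Y$ be a bounded analytic $2\times2$ matrix function on $\C^+$ with $h(\det Y)=0$, and let $\theta$ be a real polynomial. There is at most one $E\in\cU$ such that $EYe^{-i\theta\zs_3}$ is bounded on $\C^+$.
\end{lemma}

\begin{proof}
Let $E_1,E_2$ be two such functions and $Y_j=E_jYe^{-i\theta\zs_3}$. Then $(\det Y)\,E_1E_2^{-1}=Y_1\adj Y_2$ is bounded. By Lemma \ref{L1}(c), $E_1E_2^{-1}$ is bounded on $\C^+$, hence on $\C$. It is therefore equal to its value $I$ at $0$.
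\end{proof}

An analytic function $p$ on $\C^+$, with values in $\C$ or $\C^2$, is \emph{inner} if $|p|\le1$ on $\C^+$ and $|p|=1$ a.e.\ on $\R$. A scalar inner function $c$ \emph{divides} $p$ if $p/c$ is bounded, and then $p/c$ is inner. An inner vector is \emph{primitive} if only constants divide it. A primitive $p$ has $h(p)=0$.

\begin{lemma}\label{L3}
Let $p$ and $\tilde p=Ep$ be inner vectors, where $E$ is entire and unitary on $\R$, and let $h(\tilde p)=0$. Then every inner function dividing $\tilde p$ divides $p$.
\end{lemma}

\begin{proof}
If $c$ divides $\tilde p$, then $h(c)=0$. The function $p/c=E^{-1}(\tilde p/c)$ is bounded on bounded sets and has norm one a.e.\ on $\R$. Apply Lemma \ref{L1}(c) with $g=c$.
\end{proof}

Put $\|f\|_*^2=\frac1{2\pi}\int_\R|f(\zl)|^2\zl^{-2}d\zl$. For a unit vector $v\in\C^2$, let $\cI(v)$ be the set of inner vectors $p$ with $\|p-v\|_*<\infty$. For any inner vector, $1-\re v^\dagger p$ has boundary values $\frac12|p-v|^2$. Poisson's formula thus gives
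\begin{equation}\label{Julia}
\frac{1-\re v^\dagger p(i\eta)}{\eta}=\frac1{2\pi}\int_\R\frac{|p(s)-v|^2}{s^2+\eta^2}\,ds\ \uparrow\ \|p-v\|_*^2\qquad\text{as }\eta\downarrow0 .
\end{equation}
For $p\in\cI(v)$ the function $(p-v)/\zl$ lies in the Hardy space $H^2(\C^+)$. Hence $\cI(v)$ is complete for the distance $\|p-\tilde p\|_*$, and
\[
|p(\zl)-\tilde p(\zl)|\le|\zl|\,(2\im\zl)^{-1/2}\,\|p-\tilde p\|_* .
\]
So convergence in $\cI(v)$ implies locally uniform convergence, and $p(i\eta)\to v$ as $\eta\downarrow0$. By \eqref{Julia}, $|v^\dagger p(i\eta)|\ge1-\eta\|p-v\|_*^2$. Letting $\zl=i\eta\to0$ in Lemma \ref{L1}(a), we get
\begin{equation}\label{Nmass}
h(p)\le N(R,v^\dagger p)\le\|p-v\|_*^2\qquad\text{for all }R>0 .
\end{equation}

\subsection{Jost solutions}

For measurable $m$ with $|m|\le1$, let $T(x,y)=T(x,y,\zl)$ solve $T_x=i\zl(m\cdot\zs)T$ with $T(y,y)=I$. Then $T(x,y)\in\cU$ and
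\begin{equation}\label{Tbound}
\|T(x,y)\|\le\exp\Big|\im\zl\int_y^x|m|\Big|,\qquad T(x,y)=I+i\zl\int_y^xm\cdot\zs+O(\zl^2).
\end{equation}
By the Arzel\`a--Ascoli theorem, weak-$*$ convergence of $m$ in $L^\infty$ implies locally uniform convergence of $T$.

Fix unit vectors $v_\pm$ with $(e_\pm\cdot\zs)v_\pm=\pm v_\pm$. The reflection $m(x)\mapsto-m(-x)$ exchanges the two half-lines, so we give proofs for the sign $+$ only.

\begin{proposition}\label{P:Jost}
Let $m\in\X$. For every $x$ the limits
\[
f^+(x)=\lim_{R\to\infty}e^{i\zl(R-x)}T(x,R)v_+,\qquad f^-(x)=\lim_{R\to\infty}e^{i\zl(x+R)}T(x,-R)v_-
\]
exist in $\cI(v_\pm)$, depend continuously on $m\in\X$, and satisfy
\begin{equation}\label{Planch}
\|f^\pm(x)-v_\pm\|_*^2=M^\pm(x).
\end{equation}
For $\zl\in\C^+$, the functions $e^{\pm i\zl x}f^\pm(x,\zl)$ solve the first equation in \eqref{Lax}. Up to constant factors they are its only solutions $V$ with $e^{\mp i\zl x}V$ bounded as $x\to\pm\infty$.
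\end{proposition}

\begin{proof}
For $R\ge x$, the vector $f_R(x)=e^{i\zl(R-x)}T(x,R)v_+$ is inner by \eqref{Tbound}. Since $v_+^\dagger(m\cdot\zs)v_+=m\cdot e_+$, formulae \eqref{Tbound} and \eqref{Julia} give
\[
\|f_R(x)-v_+\|_*^2=\int_x^R(1-m\cdot e_+).
\]
For $R'>R$ and real $\zl$, unitarity gives $|f_{R'}(x)-f_R(x)|=|f_{R'}(R)-v_+|$. Hence $\|f_{R'}(x)-f_R(x)\|_*^2=\int_R^{R'}(1-m\cdot e_+)$. This proves the existence of the limit, \eqref{Planch}, and $\|f^+(x)-f_R(x)\|_*^2=M^+(R)$.

The last quantity is uniformly small for large $R$ along a convergent sequence in $\X$. For fixed $R$, the function $(f_R(x)-v_+)/\zl$ converges locally uniformly along such a sequence, and is bounded by $2/|\zl|$ on $\R$. This gives the continuity.

The differential equation passes to the limit, and $f^+(x,\zl)\to v_+$ as $x\to\infty$ by \eqref{Planch}. If $V$ is a solution with $e^{-i\zl x}V$ bounded, then the constant $\det(V,e^{i\zl x}f^+)$ tends to $0$ as $x\to\infty$, and so vanishes.
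\end{proof}

\subsection{Scattering data}

Let $F(x)=\big(f^+(x)\ \ f^-(x)\big)$. Then
\begin{equation}\label{Fx}
F(y)\,e^{i\zl(y-x)\zs_3}=T(y,x)F(x),
\end{equation}
so $\tau=\det F(x)$ does not depend on $x$, and $|\tau|\le1$. We take the matrix function $F(0)$ as the \emph{scattering data} of $m$. In the setting of \cite{DLSMV}, $1/\tau$ is the transmission coefficient, $F(0)^\dagger F(0)$ on $\R$ encodes the reflection coefficient, and the kernels of $F(0)$ at the zeros of $\tau$ encode the norming constants. There $\tau$ is shown to have a unimodular limit at infinity. We shall need only the weaker property $h(\tau)=0$, which can be characterized exactly.

\begin{proposition}\label{P:tree}
For $m\in\X$ the following are equivalent:
\begin{itemize}
\item[(a)] $m\in\G$;
\item[(b)] $T(b,a)\not\equiv I$ for all $a<b$;
\item[(c)] $h(T(b,a))=-(b-a)$ for all $a<b$;
\item[(d)] $h(\tau)=0$.
\end{itemize}
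\end{proposition}

\begin{proof}
Put $d(x,y)=-h(T(x,y))$. This is a pseudo-metric, and $d(x,y)=0$ exactly when $T(x,y)\equiv I$. By \eqref{Tbound} and \eqref{PL}, as $\eta\downarrow0$,
\[
1+\eta|\gamma(x)-\gamma(y)|+O(\eta^2)=\|T(x,y,i\eta)\|\le e^{\eta d(x,y)} .
\]
Together with the first part of \eqref{Tbound}, this gives
\begin{equation}\label{dbounds}
|\gamma(x)-\gamma(y)|\le d(x,y)\le|x-y| .
\end{equation}
For $P,Q\in SL_2(\C)$ and $p\in\C^2$ we have
\begin{equation}\label{Ptol}
\|PQ\|\,|p|\le|Pp|\,\|Q\|+\|P\|\,|Q^{-1}p| .
\end{equation}
Indeed, let $|p|=1$, and define the unit vector $q\perp p$ by $q^\dagger w=\det(p,w)$. Then $PQ=Ppp^\dagger Q+Pqq^\dagger Q$ and $q^\dagger Qw=\det(Q^{-1}p,w)$, which gives \eqref{Ptol}.

Take $P=T(x,y)$, $Q=T(y,z)$ and $p=T(y,w)v$, and maximize over unit vectors $v$. By \eqref{trop},
\[
d(x,z)+d(y,w)\le\max\{d(x,w)+d(y,z),\ d(x,y)+d(z,w)\}.
\]
A metric space with this four-point property embeds isometrically in a real tree \cite[Chapter 3]{Ev}. This is a metric space in which any two points are joined by a unique arc, and that arc is isometric to an interval. So there is a $1$-Lipschitz path $\alpha$ in a real tree with $\operatorname{dist}(\alpha(x),\alpha(y))=d(x,y)$.

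(a)$\Rightarrow$(b). Suppose $d(a,b)=0$ with $a<b$, and put $H(x)=d(a,x)$. The set $\alpha([x,y])$ contains the arc from $\alpha(x)$ to $\alpha(y)$. This arc has a point at distance $\frac12(H(x)+H(y)-d(x,y))$ from $\alpha(a)$. Hence $d(x,y)\le H(x)+H(y)-2\min_{[x,y]}H$, and \eqref{height} follows from \eqref{dbounds}.

(b)$\Rightarrow$(a). Hambly and Lyons \cite{HL} proved that all iterated integrals of a tree-like path of bounded variation vanish. The Taylor coefficients of $T(b,a)-I$ are linear combinations of the iterated integrals of $\gamma|_{[a,b]}$.

(b)$\Rightarrow$(c). Now $\alpha$ is injective, so $\alpha([a,b])$ is isometric to an interval and $d$ is additive along partitions of $[a,b]$. By \eqref{dbounds}, $d(a,b)$ is at least the length $b-a$ of $\gamma|_{[a,b]}$, and equality follows.

(c)$\Rightarrow$(d). Put $\chi(x)=h(f^+(x))$, so that $0\le\chi\le M^+$ by \eqref{Nmass} and \eqref{Planch}. For $x<y<z$, apply \eqref{Ptol} and \eqref{trop} to $P=T(x,y)$, $Q=T(y,z)$ and $p=e^{i\zl y}f^+(y)$. The result is
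\[
\chi(y)\ge\min\{\chi(x),\ 2(z-y)+\chi(z)\}.
\]
Taking $z$ large gives $\chi(x)\le\chi(y)\le M^+(y)$. Letting $y\to\infty$ gives $\chi\equiv0$. Likewise $h(f^-(x))=0$. By \eqref{Fx}, $\tau\,T(b,a)=F(b)e^{i\zl(b-a)\zs_3}\adj F(a)$. The right side is a sum of two matrices of rank at most one, with norms
\[
e^{-(b-a)\im\zl}|f^+(b)||f^-(a)|\qquad\text{and}\qquad e^{(b-a)\im\zl}|f^-(b)||f^+(a)| .
\]
Their values of $h$ are $b-a$ and $-(b-a)$. Hence $h(\tau)-(b-a)=-(b-a)$.

(d)$\Rightarrow$(b). If $T(b,a)\equiv I$, then \eqref{Fx} gives
\begin{equation}\label{tauloop}
\tau=e^{i\zl(b-a)}\det\big(f^+(b),f^-(a)\big),
\end{equation}
so $h(\tau)\ge b-a$.
\end{proof}

\begin{remark}\label{R:inj}\normalfont
If $\gamma$ is locally injective, then Assumption \ref{HP2} holds. Indeed, a function $H$ as in \eqref{height} is constant on no interval, because $|\gamma'|=1$. Let $x_*$ be a maximum point of $H$. The component $(x,y)$ of $\{H>c\}$ containing $x_*$ shrinks to $x_*$ as $c\uparrow H(x_*)$, and $\gamma(x)=\gamma(y)$ by \eqref{height}.

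In particular $\cS\subset\G$. Moreover $h(\tau)=\inf_{\zl\in\C^+}(-\log|\tau(\zl)|)/\im\zl$ is upper semicontinuous on $\X$. So $\G$ is a dense $G_\delta$ subset of $\X$.
\end{remark}

\subsection{Reconstruction of the potential}

Let $p\in\cI(v_+)$. We call a measurable $\mu:[0,\infty)\to\R^3$ with $|\mu|\le1$ \emph{compatible} with $p$ if its transfer matrix satisfies
\[
|p(x,\zl)|\le1\quad\text{for all }x\ge0,\ \zl\in\C^+,\qquad\text{where }p(x,\zl)=e^{-i\zl x}T(x,0,\zl)p(\zl).
\]
Each $m\in\X$ is compatible with its own $f^+(0)$.

\begin{proposition}\label{P:inv}
Let $p\in\cI(v_+)$ be primitive. There is exactly one $m$ compatible with $p$. It satisfies $|m|=1$ a.e., $m-e_+\in L^2(0,\infty)$ and $f^+(0)=p$. If $p_n\to p$ in $\cI(v_+)$ and $\mu_n$ is compatible with $p_n$, then $\|\mu_n-m\|_{L^2(0,\infty)}\to0$.
\end{proposition}

\begin{proof}
\emph{Properties.} Let $\mu$ be compatible with $p$. By \eqref{Tbound} and \eqref{Julia}, as $\eta\downarrow0$,
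\[
0\le\frac{1-\re v_+^\dagger p(x,i\eta)}{\eta}\longrightarrow\|p-v_+\|_*^2-\int_0^x(1-\mu\cdot e_+).
\]
Hence, even without primitivity,
\begin{equation}\label{massineq}
\tfrac12\|\mu-e_+\|_{L^2(0,\infty)}^2\le\int_0^\infty(1-\mu\cdot e_+)\le\|p-v_+\|_*^2 .
\end{equation}
Next, \eqref{Tbound} gives $|p(\zl)|\le\exp\big(-\im\zl\int_0^x(1-|\mu|)\big)$. Since $h(p)=0$, we get $|\mu|=1$ a.e. By Proposition \ref{P:Jost}, $p=c\,f^+(0)$, where $c(\zl)=\lim_{x\to\infty}v_+^\dagger p(x,\zl)$ is analytic and $|c|\le1$. Comparing boundary values, we see that $c$ is inner, hence constant. Letting $\zl=i\eta\to0$ gives $c=1$. By \eqref{Planch}, equality holds throughout \eqref{massineq}.

\emph{Uniqueness.} Choose a coordinate vector $w$ with $h(\det(p,w))=0$, and put $Y=(p\ \ w)$. For compatible $\mu$ and $x\ge0$, the matrix $T(x,0)Ye^{-i\zl x\zs_3}$ is bounded on $\C^+$. Lemma \ref{L2} then determines $T(x,0)$, and hence $\int_0^x\mu$.

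\emph{Stability.} Every weak-$*$ limit point of $(\mu_n)$ is compatible with $p$. So, given such a sequence, $m$ exists and $\mu_n\to m$ weak-$*$. By \eqref{massineq}, $\limsup\|\mu_n-e_+\|_{L^2}\le\|m-e_+\|_{L^2}$. The convergence is therefore strong.

\emph{Existence.} It remains to produce one such sequence. For $\ep>0$ put
\[
q_0(z)=p\Big(\frac i\ep\,\frac{1-z}{1+z}\Big),\qquad p_\ep(\zl)=q_0(e^{2i\ep\zl})=p(\ep^{-1}\tan\ep\zl).
\]
Then $q_0$ is inner on the unit disc, $p_\ep$ is inner on $\C^+$, and $\|p_\ep-v_+\|_*=\|p-v_+\|_*$ by \eqref{Julia}. Since $p_\ep\to p$ pointwise, $(p_\ep-v_+)/\zl$ converges weakly in $H^2$, and then strongly. So $p_\ep\to p$ in $\cI(v_+)$.

For $j=0,1,\dots$, choose $n_j\in\mathbb S^2$ with $(n_j\cdot\zs)q_j(0)=q_j(0)$, and set
\begin{equation}\label{strip}
\Pi_j=\tfrac12(I-n_j\cdot\zs),\qquad q_{j+1}(z)=(I-\Pi_j+z^{-1}\Pi_j)\,q_j(z).
\end{equation}
Each $q_{j+1}$ is analytic, because $\Pi_jq_j(0)=0$, and is therefore inner. Let $\mu_\ep=n_j$ on $[j\ep,(j+1)\ep)$. Since $e^{-i\zl\ep}e^{i\zl\ep\,n_j\cdot\zs}=I-\Pi_j+e^{-2i\ep\zl}\Pi_j$, we have $p_\ep(j\ep,\zl)=q_j(e^{2i\ep\zl})$. By \eqref{Tbound}, $|p_\ep(x,\zl)|$ is nondecreasing in $x$. Hence $\mu_\ep$ is compatible with $p_\ep$.
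\end{proof}

The recursion \eqref{strip} replaces the Marchenko equation: $m$ is the $L^2$ limit of the step functions $\mu_\ep$. Define
\[
\cD=\big\{F=(p^+\ \ p^-):\ p^\pm\in\cI(v_\pm)\text{ primitive},\ h(\det F)=0\big\},
\]
with the topology of $\cI(v_+)\times\cI(v_-)$.

\begin{theorem}\label{thm:IST}
The scattering map $m\mapsto F(0)$ is a homeomorphism of $\G$ onto $\cD$.
\end{theorem}

\begin{proof}
Let $m\in\G$. Then $h(\tau)=0$, so $h(f^\pm(0))=0$. By Lemma \ref{L3} and \eqref{Fx}, an inner function $c$ dividing $f^+(0)$ divides $f^+(x)$ for all $x$. Thus $|c(\zl)|\ge|f^+(x,\zl)|\to1$ as $x\to\infty$, and $c$ is constant. The same holds for $f^-(0)$, so $F(0)\in\cD$.

Conversely, Proposition \ref{P:inv}, applied on each half-line, shows that every element of $\cD$ comes from exactly one $m\in\X$. This $m$ lies in $\G$ by Proposition \ref{P:tree}. Continuity in the two directions is contained in Propositions \ref{P:Jost} and \ref{P:inv}.
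\end{proof}

\subsection{Time evolution of the scattering data}\label{sub:time}

Let $m(x,t)$ be a classical solution, and let $F(x,t)$ be the matrix $F(x)$ of the profile $m(\cdot,t)$. Let $\Psi(x,t)\in\cU$ solve both equations \eqref{Lax}, with $\Psi(0,0)=I$.

\begin{proposition}\label{P:time}
With $\theta=\zl x+2\zl^2t$, we have $F(x,t)=\Psi(x,t)F(0,0)e^{-i\theta\zs_3}$.
\end{proposition}

\begin{proof}
Fix $\zl\in\C^+$ and let $p(x,t)$ be the first column of the right side. Then $p(x,0)=f^+(x,0)\to v_+$ as $x\to\infty$, and $p_t=(B-2i\zl^2)p$. As $x\to\infty$, the matrix $B-2i\zl^2$ tends to $2i\zl^2(e_+\cdot\zs-I)$, locally uniformly in $t$. This limit annihilates $v_+$. Hence $p(x,t)\to v_+$ for every $t$, and $p=f^+$ by Proposition \ref{P:Jost}. The second column is treated alike.
\end{proof}

\subsection{Inverse scattering transform}

We now state the main result.

\begin{theorem}\label{thm:main}
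Let $m_0\in\G$ have scattering data $F_0$.
\begin{itemize}
\item[(i)] For every $t\in\R$ there is exactly one $E_t\in\cU$ such that
\begin{equation}\label{fact}
F_t=E_t\,F_0\,e^{-2i\zl^2t\zs_3}\quad\text{is bounded on }\C^+ .
\end{equation}
Moreover $F_t\in\cD$ and $\det F_t=\det F_0$. Let $\Phi_t(m_0)\in\G$ be the profile with scattering data $F_t$.
\item[(ii)] The map $(t,m_0)\mapsto\Phi_t(m_0)$ is continuous from $\R\times\G$ to $\G$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$. On $\cS$ it is the classical flow. Thus, for any $m_n\in\cS$ with $m_n\to m_0$ in $\X$, the classical solutions $m_n(t)$ satisfy
\[
\sup_{|t|\le t_0}\|m_n(t)-\Phi_t(m_0)\|_{L^2}\to0\qquad\text{for every }t_0>0 .
\]
\item[(iii)] Put $m(\cdot,t)=\Phi_t(m_0)$, and define $\gamma$ by $\gamma_x=m$ and $\gamma(0,t)\cdot\zs=-iE_t'(0)$. Then $\gamma$ is continuous and solves the binormal flow in the weak form of \cite{JS1}: for all $X\in C_c^\infty(\R^3;\R^3)$,
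\begin{equation}\label{weak}
\frac d{dt}\int_\R X(\gamma)\cdot m\,dx=-\int_\R D(\operatorname{curl}X)(\gamma):m\otimes m\,dx .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
Uniqueness of $E_t$ is Lemma \ref{L2}. Suppose that $E_t$ exists. The columns of $F_t$ are bounded and have unit norm a.e.\ on $\R$, so they are inner. On $\R$ they differ from those of $F_0$ by $O(\min\{1,|\zl|\})$, so they belong to $\cI(v_\pm)$. Since $\det F_t=\det F_0$, each has $h=0$, and is primitive by Lemma \ref{L3}. Thus $F_t\in\cD$.

For $m_0\in\cS$, Proposition \ref{P:time} shows that $E_t=\Psi(0,t)$ solves \eqref{fact}, and that $\Phi_t(m_0)$ is the classical solution.

Now let $m_n\to m_0$ in $\G$ and $t_n\to t$. Let $F^n$ be the scattering data of $m_n$ and $\tau_n=\det F^n$. Suppose that \eqref{fact} has a solution $E_n$ for $(m_n,t_n)$, and put $\tilde F^n=E_nF^ne^{-2i\zl^2t_n\zs_3}$. Both $F^n$ and $\tilde F^n$ have norm at most $\sqrt2$, so
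\[
\|\tau_nE_n\|=\|\tilde F^ne^{2i\zl^2t_n\zs_3}\adj F^n\|\le2e^{2|t_n||\zl|^2}\qquad\text{on }\C^+ .
\]
Choose $\zl_0\in\C^+$ with $\det F_0(\zl_0)\ne0$. Since $\tau_n(\zl_0)\to\det F_0(\zl_0)$, Lemma \ref{L1}(a) bounds $N(R,\tau_n)$ uniformly for large $n$, for each $R>|\zl_0|$. By Lemma \ref{L1}(c) and symmetry, the $E_n$ are locally uniformly bounded on $\C$.

Any limit point $E$ of $(E_n)$ lies in $\cU$. It solves \eqref{fact} for $(m_0,t)$, because $\|\tilde F^n\|\le\sqrt2$. So $E_t$ exists, and by uniqueness the whole sequence converges to it. On $\R$, the functions
\[
\zl^{-1}\big(E_ne^{\mp2i\zl^2t_n}-E_te^{\mp2i\zl^2t}\big)
\]
tend to zero locally uniformly and are bounded by $2/|\zl|$. Since $F^n\to F_0$ in $\cD$ and $E_n$ is unitary on $\R$, it follows that $\tilde F^n\to F_t$ in $\cD$. Theorem \ref{thm:IST} gives $\Phi_{t_n}(m_n)\to\Phi_t(m_0)$.

Taking $m_n\in\cS$ in this argument proves existence in (i). Taking arbitrary $m_n\in\G$ then proves joint continuity, and hence uniform convergence on compact time intervals. If $E$ solves \eqref{fact} for $(F_0,s)$ and $\tilde E$ solves it for $(F_s,t)$, then $\tilde EE$ solves it for $(F_0,t+s)$. This is the group law.

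For a classical solution, the terms of order $\zl$ in \eqref{Lax} give $\gamma_t=m\wedge m_x$. In general we have $|\gamma(x,t)-\gamma(0,t)|\ge|x|-M^+(0)-M^-(0)$, with $M^\pm$ computed at time $t$. So $X(\gamma)$ has compact support in $x$, uniformly for bounded $t$ and along convergent sequences of data. For classical solutions, \eqref{weak} is then the computation of \cite[Lemma 1]{JS1}. Along an approximating sequence, $E_t'(0)$ and $m$ converge locally uniformly in $t$, the latter in $L^2$. Hence $\gamma$ converges locally uniformly, and the time integral of \eqref{weak} passes to the limit.
\end{proof}

The proof also shows that $m_n\wedge\partial_xm_n$ converges to $\gamma_t$ in distributions, for every smoothing of $m_0$. With this meaning of $m\wedge m_x$, the equation $m_t=(m\wedge m_x)_x$ holds. No length is lost in the limit and no oscillations appear, which settles the question of \cite{JS1} in the present setting of curves on the line with data in $\G$.

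\section{Necessity of the geometric assumption}\label{sec:3}

By \eqref{tauloop}, a tree-like arc is seen by $\tau$ only through a factor $e^{i\zl(b-a)}$. We show that an arbitrarily small perturbation turns this factor into many fast solitons, which carry a fixed amount of $L^2$ norm to infinity.

\begin{theorem}\label{thm:sharp}
Let $m_0\in\X\setminus\G$ and $t\ne0$. There are $c>0$ and $m_k\in\cS$ such that $m_k\to m_0$ in $\X$ and
\[
\int_k^\infty\big(1-\Phi_t(m_k)\cdot e_+\big)\,dx\ge c\qquad\text{for all }k\in\mathbb N .
\]
In particular, no subsequence of $\Phi_t(m_k)$ converges in $\X$.
\end{theorem}

\begin{proof}
By Proposition \ref{P:tree} there are $a<b$ with $T(b,a)\equiv I$. Choose $x_0\in(a,b)$ with $\gamma(x_0)\ne\gamma(a)$, and put
\[
\ell=b-a,\qquad U=T(x_0,a)=T(x_0,b),\qquad\rho=-h(U).
\]
By \eqref{dbounds}, $\rho>0$. The vectors $w\in\C^2$ with $h(Uw)>-\rho$ form a proper subspace. Choose linearly independent $w_+,w_-$ outside it, and $n_\pm\in\mathbb S^2$ with $(n_\pm\cdot\zs)w_\pm=\pm w_\pm$. Fix $k$.

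\emph{Step 1: modification outside the arc.} Choose $u\in\X$ with $\|u-m_0\|_{L^2}<1/k$ and $u=m_0$ on $[a,b]$. Outside $[a,b]$ let $u$ be a step function with finitely many steps, equal to $n_+$ just right of $b$ and to $n_-$ just left of $a$. We arrange that consecutive values on either side are never antipodal. In Steps 1 and 2, $f^\pm$ and $\tau$ refer to $u$.

Across a step of length $s$ and value $n$,
\begin{equation}\label{step}
e^{i\zl s}\,T(x,x+s)=\tfrac12(I+n\cdot\zs)+\tfrac12e^{2i\zl s}(I-n\cdot\zs).
\end{equation}
Hence $f^+(b)$ is a finite sum of constant vectors times exponentials $e^{is\zl}$ with $s\ge0$. Its constant term is a product of projections $\frac12(I+n\cdot\zs)$ applied to $v_+$. This is a nonzero multiple of $w_+$. Likewise the constant term of $f^-(a)$ is a nonzero multiple of $w_-$. It follows that $h(Uf^+(b))=h(Uf^-(a))=-\rho$. By \eqref{tauloop} and \eqref{Fx},
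\[
h(\tau)=\ell,\qquad h(f^+(x_0))+h(f^-(x_0))=\ell-2\rho .
\]

\emph{Step 2: creation of eigenvalues.} For a unit vector $w$ put
\[
\tau_1=\big(w^\dagger f^+(x_0)\big)\det\big(w,f^-(x_0)\big).
\]
Choosing $w$ outside two proper subspaces, we get $h(\tau_1)=\ell-2\rho$. Define $n\in\mathbb S^2$ by $\frac12(I-n\cdot\zs)=ww^\dagger$. Let $u_\ep$ equal $u$ for $x<x_0$, equal $n$ on $[x_0,x_0+\ep]$, and equal $u(x-\ep)$ for $x>x_0+\ep$. Then $u_\ep\to u$ in $\X$ as $\ep\to0$. By \eqref{step}, the function $\tau$ of $u_\ep$ is
\[
\tau_\ep=\tau+(e^{2i\ep\zl}-1)\,\tau_1 .
\]
Take $\ep=e^{-2\rho K}$ and let $K\to\infty$. Then $K^{-1}\log|e^{2i\ep Kz}-1|\to-2\rho$ locally uniformly on $\C^+$. Write $y=\im z$. By Lemma \ref{L1}(b), the subharmonic functions $W_K(z)=K^{-1}\log|\tau_\ep(Kz)|\le0$ converge locally in measure to
\[
W=\max\{-\ell y,\ -2\rho-(\ell-2\rho)y\}=-\ell y+2\rho\,(y-1)_+ ,
\]
because the two terms of the maximum differ for $y\ne1$. A sequence of subharmonic functions bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Hor}. Hence $W_K\to W$ in $L^1_{\rm loc}$, and $\Delta W_K\to\Delta W$ weakly.

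Now $\Delta W_K$ is $2\pi/K$ times the counting measure of the zeros of $\tau_\ep(K\,\cdot)$, and $\Delta W$ is $2\rho$ times length measure on the line $y=1$. Put
\[
D_r=\{\zl:\ |\zl-K(i-\operatorname{sign}t)|<rK\}.
\]
The disc $D_{1/8}$ thus contains at least $\rho K/(4\pi)-o(K)$ zeros of $\tau_\ep$, counted with multiplicity.

Fix $x_*<a$ such that $u=e_-$ on $(-\infty,x_*+1]$. Then fix $K$ so large that $D_{1/8}$ contains more than $\rho K/20$ zeros, and
\[
\|u_\ep-u\|_{L^2}<1/k,\qquad k-x_*\le|t|K,\qquad2\cdot2^{-\rho K/20}+e^{-|t|K^2}\le e^{-\rho K/40}.
\]
Choose $m_k\in\cS$, equal to $e_-$ on $(-\infty,x_*]$, with $\|m_k-u_\ep\|_{L^2}<1/k$. By Proposition \ref{P:Jost} and Hurwitz's theorem, we can take it so close to $u_\ep$ that its function $\tau$ also has more than $\rho K/20$ zeros in $D_{1/8}$.

\emph{Step 3: escape.} From now on $F$, $f^\pm$, $\tau$ and $\Psi$ refer to the classical solution with datum $m_k$. Put $\theta_*=\zl(k-x_*)+2\zl^2t$. By Proposition \ref{P:time},
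\[
F(k,t)\,e^{i\theta_*\zs_3}\adj F(x_*,0)=\tau\,\Psi(k,t)\Psi(x_*,0)^{-1}.
\]
We have $f^-(x_*,0)=v_-$. Apply both sides to a unit vector $v$ with $\det(v,v_-)=1$. We find that
\[
G=f^+(k,t)+e^{-2i\theta_*}\det\big(f^+(x_*,0),v\big)\,f^-(k,t)
\]
is $\tau$ times an entire function. So $G$ vanishes at the zeros of $\tau$, with multiplicity. On $D_{1/2}$,
\[
\im\theta_*=\im\zl\,(k-x_*+4t\re\zl)\le-|t|K^2/2 .
\]
There the second term of $G$ has norm at most $e^{-|t|K^2}$, and $|G|\le2$.

A Blaschke factor of the disc $D_{1/2}$ with its zero in $D_{1/8}$ has modulus less than $1/2$ on $D_{1/8}$. Dividing $G$ by these factors gives $|G|\le2\cdot2^{-\rho K/20}$ on $D_{1/8}$. Therefore
\[
|f^+(k,t,\zl)|\le e^{-\rho K/40}\qquad\text{on }D_{1/8}.
\]
The circle $|\zl|=\sqrt2K$ meets $D_{1/8}$ in an arc of angle at least $1/6$, on which $\sin\vartheta\ge1/2$. By \eqref{Planch} and \eqref{Nmass},
\[
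\int_k^\infty\big(1-\Phi_t(m_k)\cdot e_+\big)\,dx\ge N\big(\sqrt2K,\,v_+^\dagger f^+(k,t)\big)\ge\frac{\sqrt2}{\pi K}\cdot\frac1{12}\cdot\frac{\rho K}{40}.
\]
The right side is a positive constant independent of $k$. Along a convergent sequence in $\X$, the integrals on the left would tend to zero.
\end{proof}

\section{Classes of solutions}\label{sec:4}

\subsection{Rough and polygonal profiles}

By Remark \ref{R:inj}, Theorem \ref{thm:main} applies to each $m_0\in\X$ of the following kinds.
\begin{itemize}
\item[1.] Tangents of curves without self-intersections.
\item[2.] Profiles that are locally of vanishing mean oscillation, in particular continuous profiles and those in $H^{1/2}_{\rm loc}$. On a short interval the mean of $m_0$ has norm close to $1$, so $\gamma$ is locally injective. All data of \cite{DLSMV} are of this kind.
\item[3.] Profiles with one-sided limits everywhere and $m_0(x+)\ne-m_0(x-)$. Near each point $x$, the component of $\gamma$ along $m_0(x+)+m_0(x-)$ is strictly increasing. This includes polygonal lines with arbitrary side lengths and arbitrary angles short of a reversal.
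\end{itemize}
For a single corner, $m_0=e_\pm$ on $\R_\pm$ with $e_+\ne-e_-$, the solution is self-similar, since by continuity $\Phi$ inherits the scaling symmetry of \eqref{HF}. Every smoothing of the corner converges to this solution. On the other hand, Theorem \ref{thm:sharp} applies to the sharp wall $m_0=e_3\operatorname{sign}x$, and to the profile equal to $-e_3$ on an interval and to $e_3$ elsewhere.

\subsection{Infinitely many solitons}

Let $e_\pm=e_3$, with $v_+,v_-$ the standard basis of $\C^2$. Let $\zl_1,\zl_2,\dots$ be distinct points of $\C^+$, and let $b_1,b_2,\dots$ be nonzero constants. The $n$-soliton profile $m_n\in\cS$, given in closed form in \cite{FT,DLSMV}, has rational scattering data $F^n$ with
\[
\det F^n=\prod_{j\le n}\frac{1-\zl/\zl_j}{1-\zl/\bar\zl_j},\qquad F^n(\zl_j)\begin{pmatrix}1\\-b_j\end{pmatrix}=0\quad(j\le n).
\]
Infinite soliton solutions of NLS were constructed in \cite{Kam}. Here we obtain an exact criterion, with no condition on the $b_j$.

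\begin{theorem}
The profiles $m_n$ converge in $\X$ if and only if $\sum_j\im\zl_j/|\zl_j|^2<\infty$. In that case the limit $m$ belongs to $\G$, and the $n$-soliton solutions converge to $\Phi_t(m)$ in $L^2$, locally uniformly in $t$.
\end{theorem}

\begin{proof}
On $\R$ the matrix $F^n$ has unit columns and unimodular determinant, so it is unitary. Let $n<n'$ and $Q=F^{n'}(F^n)^{-1}$. For $j\le n$, the range of $\adj F^n(\zl_j)$ lies in $\ker F^n(\zl_j)=\ker F^{n'}(\zl_j)$. So the rational function $Q$ has no poles in $\C^+$, and its columns are inner. Also $Q(0)=I$, so $\operatorname{tr}Q'(0)=(\det Q)'(0)$. Use the Hilbert--Schmidt norm inside $\|\cdot\|_*$, and apply \eqref{Julia} to the columns of $Q$. This gives
\[
\|F^{n'}-F^n\|_*^2=\|Q-I\|_*^2=-\re\big(i\operatorname{tr}Q'(0)\big)=2\sum_{n<j\le n'}\frac{\im\zl_j}{|\zl_j|^2}.
\]
For $n=0$, with $F^0=I$, the left side is $\int(1-m_{n'}\cdot e_3)$ by \eqref{Planch}. So the condition is necessary.

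If it holds, then $F^n$ converges in $\cI(v_+)\times\cI(v_-)$ to some $F$. The function $\det F$ is a Blaschke product with simple zeros $\zl_j$, so $h(\det F)=0$. A nonconstant inner function dividing a column of $F$ divides $\det F$, and so vanishes at some $\zl_j$. The relation $F(\zl_j)(1,-b_j)^T=0$ would then make both columns vanish at $\zl_j$, and the zero of $\det F$ would be double. Hence $F\in\cD$, and Theorems \ref{thm:IST} and \ref{thm:main} apply.
\end{proof}

\section{Conclusions and open problems}\label{sec:5}

We have constructed the IST for \eqref{HF} on the set $\G$, used it to extend the classical flow continuously to $\G$, and shown that the flow extends continuously to no other point of $\X$. Eigenvalues and spectral singularities play no role in the argument. What matters is that $\tau$ does not decay exponentially in $\C^+$, and this holds exactly when the curve does not retrace itself.

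The uniqueness proved here is that of the limit of classical solutions, and of the solution of \eqref{fact}. We do not claim uniqueness among all solutions of \eqref{weak}. Continuity is proved in the $L^2$ topology, and we have not studied the persistence of higher regularity. Closed curves, data that do not decay (including some of those in \cite{BLTV}), and the anisotropic Landau--Lifshitz equation lie outside the present results.

\appendix
\section{Proof of Lemma \ref{L1}}\label{sec:A}

For $\zl$ in the upper half-disc of radius $R$, the harmonic measure of the arc has density
\[
P_R(\zl,\vartheta)=\frac{2\im\zl\,\sin\vartheta}{\pi R}\cdot\frac{R^2(R^2-|\zl|^2)}{|Re^{i\vartheta}-\zl|^2\,|Re^{i\vartheta}-\bar\zl|^2}.
\]
With $r=|\zl|/R$, the last factor lies between $(1-r^2)/(1+r)^4$ and $(1-r^2)/(1-r)^4$. The upper bound is at most $12$ for $r\le1/2$. Let $G$ be analytic on $\C^+$, bounded on bounded sets, with $\|G\|\le1$ a.e.\ on $\R$. Jensen's inequality for bounded analytic functions on the half-disc, applied to $w_1^\dagger Gw_2$ for unit vectors $w_1,w_2$, gives
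\begin{equation}\label{Jensen}
\log\|G(\zl)\|\le\int_0^\pi P_R(\zl,\vartheta)\log\|G(Re^{i\vartheta})\|\,d\vartheta .
\end{equation}

(a) The first inequality is \eqref{Jensen} for $G=g$, with the lower bound on $P_R$. Letting $R\to\infty$ in it gives $|g(\zl)|\le\exp(-\im\zl\,\limsup_RN(R,g))$. Hence $\limsup_RN(R,g)\le h(g)$. Conversely $N(R,g)\ge h(g)$ by \eqref{PL}.

(b) The norm of $G$ is comparable to the largest modulus of its entries. Each nonzero entry is a constant times $e^{ia\zl}g$, where $a$ is its value of $h$, $|g|\le1$ and $h(g)=0$. For such $g$ and $0<r_1<r_2$, with $z=re^{i\vartheta}$, part (a) gives
\[
\int_{r_1}^{r_2}\!\!\int_0^\pi\frac1K\log\frac1{|g(Kz)|}\,\sin\vartheta\;r\,d\vartheta\,dr=\frac\pi2\int_{r_1}^{r_2}r^2N(Kr,g)\,dr\longrightarrow0 .
\]
The integrand is nonnegative, so $K^{-1}\log|g(Kz)|\to0$ in $L^1_{\rm loc}(\C^+)$.

(c) Insert $\log\|G\|\le\log C+\log(1/|g|)$ in \eqref{Jensen} and use the upper bound on $P_R$. The last assertion follows on letting $R\to\infty$. \qed

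\end{document}
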